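\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand\cat{{\rm CAT}}
\newcommand\tW{\widetilde W}
\newcommand\tZ{\widetilde Z}
\newcommand\tS{\widetilde\Sigma}
\newcommand\bY{\overline Y}
\newcommand\bZ{\overline Z}
\newcommand\cG{\mathcal G}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Tameness of singular $3$-manifolds]{Tameness of locally $\cat(0)$ $3$-manifolds with Gromov hyperbolic universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a topological $3$-manifold with finitely generated fundamental group is tame if it carries a complete locally $\cat(0)$ metric whose universal cover is Gromov hyperbolic. The metric need not be smooth or polyhedral, no local negativity or lower curvature bound is assumed, and parabolics are allowed. In particular, Marden's conjecture holds for all complete locally $\cat(-1)$ $3$-manifolds. We drill out geodesic graphs, show that the resulting branched spaces are $\cat(0)$, and replace the usual area estimate for surfaces by a coarse counting argument.
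\end{abstract}

\maketitle
\tableofcontents

A $3$-manifold is \emph{tame} if it is homeomorphic to the interior of a compact manifold. Marden \cite{Ma} asked whether every complete hyperbolic $3$-manifold with finitely generated fundamental group is tame. Bonahon \cite{Bon} proved this for freely indecomposable groups, and Agol \cite{Ag} and Calegari--Gabai \cite{CG} proved it in general. Soma \cite{So} simplified the proof, and Bowditch \cite{Bow1} treated Riemannian metrics of pinched negative curvature. Belegradek \cite[Question 2.6]{Be} asks how far the pinching can be relaxed.

Choi \cite{Ch} gave a piecewise linear approach for hyperbolic manifolds without parabolics, and suggested that it should extend to negatively curved polyhedral manifolds. There are two obstacles to going beyond Riemannian negative curvature. In a singular space geodesics may branch and overlap, and cannot be perturbed into a link. Without local negativity there is no area bound for surfaces, and without a lower curvature bound there is no Margulis lemma. This paper removes both obstacles.

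Throughout, $M$ is a connected topological $3$-manifold without boundary, with a complete locally $\cat(0)$ length metric. We assume that its universal cover $X$ is Gromov hyperbolic and that $\Gamma=\pi_1(M)$ is finitely generated. A \emph{core} is a compact $3$-dimensional submanifold whose inclusion is a homotopy equivalence.

\begin{thmA}
If $M$ is open and orientable, every compact subset of $M$ lies in a core. Thus each end has an exiting sequence of embedded surfaces whose genus is that of the corresponding boundary component of a core.
\end{thmA}

\begin{thmB}
$M$ is tame.
\end{thmB}

Theorem B applies to every complete locally $\cat(-1)$ metric. This includes the piecewise hyperbolic metrics satisfying the link condition, hyperbolic cone metrics along links with angles at least $2\pi$, and smooth metrics of curvature at most $-1$. It also applies to nonpositively curved cubulations and to smooth metrics with flat regions, as long as $X$ is Gromov hyperbolic. We prove nothing when $X$ is not hyperbolic, and we do not know whether the $\cat(0)$ condition can be weakened to uniform contractibility.

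Several ideas are borrowed. The use of tame covers of compact submanifolds goes back to Freedman and Agol. Tightening surfaces in the complement of geodesics is the method of \cite{CG,So}. Souto \cite{Sou} deduced tameness from an exhaustion by cores by pulling a compressing curve tight, and the use of the Thurston norm also follows \cite{Sou,CG}. The classical tameness theorem is an input, through Simon's conjecture.

The paper has three parts. Part 1 shows that drilling a suitable geodesic graph out of $X$ gives $\cat(0)$ spaces (Theorem C). Part 2 proves coarse substitutes for the bounded diameter lemma of Thurston and Bonahon in these spaces. Part 3 proves Theorems A and B.

\part{Drilling geodesic graphs}

\section{Introduction to Part 1}

A \emph{geodesic graph} is a closed connected subset $W\subset M$ which is a graph with finitely many vertices and edges, each edge being a local geodesic segment or ray. Let $\tW\subset X$ be its preimage. Every small open ball about $x\in X$ meets $\tW$ in a finite, possibly empty, union of radii which meet only at $x$. We call such balls \emph{star balls}.

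We say that $W$ is \emph{peakless} if, for all $q\in X$ and $w\in\tW$, the function $d(q,\cdot)$ increases strictly along one of the radii at $w$. This is automatic when $w$ is interior to a geodesic in $\tW$.

A \emph{partial cover} along $W$ is a local homeomorphism $p:Y\to X$ from a connected Hausdorff space with the following property. Every point has a star ball $U$ such that each component of $p^{-1}(U)$ either maps homeomorphically onto $U$ or covers $U-\tW$. Partial covers of $M$ are defined in the same way.

The \emph{completion} $\bY$ is obtained as follows. For each $x\in\tW$ and each component of the second kind over a small star ball about $x$, add one \emph{branch point} over $x$. The completed components form a basis for the topology, and $p$ extends to $\bY$. The length of a path is the length of its projection, and distance is the infimum of lengths.

\begin{thmC}
Let $Y$ be a simply connected partial cover along a peakless geodesic graph. Then $Y$ is contractible and $\bY$ is a complete $\cat(0)$ space.
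\end{thmC}

For disjoint geodesics in a Riemannian manifold this is a familiar property of branched covers; see \cite{Gr,So,Al}. Here vertices must be allowed, and there are no smooth charts.

\section{Preliminary}

\subsection{$\cat(0)$ $3$-manifolds}
We use \cite{BH} for standard facts. The space $X$ is proper, its geodesics extend to lines, and its spaces of directions are compact $\cat(1)$ spaces \cite{LN}. Fix an integer $\delta\ge1$ such that triangles in $X$ are $\delta$-slim.

For each $q\in X$, the map $d(q,\cdot):X-\{q\}\to(0,\infty)$ is a trivial $S^2$-bundle. Indeed, by P.~Thurston \cite{Th} the distance spheres are $2$-spheres and the geodesic retractions between them are cell-like. These retractions are therefore uniform limits of homeomorphisms, and the theorem of Dyer--Hamstrom \cite{DH} gives the bundle structure. (See \cite{LNS} for the analogue in dimension four.) In particular $X\cong\mathbb R^3$, and $M$ is $P^2$-irreducible.

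A radius meets each concentric sphere once. By isotopy extension in the spheres, a star ball $(U,U\cap\tW)$ is an open cone on a sphere with finitely many marked points. So geodesic graphs are locally tame, hence tame \cite{Bi}. Also, the components of the second kind over concentric star balls correspond bijectively, so $\bY$ is well defined.

The torsion-free group $\Gamma$ acts on $X\cup\partial X$ as a convergence group, and acts properly discontinuously off its limit set \cite{Tuk}. It is \emph{elementary} if it is trivial, is generated by a loxodromic, or consists of parabolics with a common fixed point. In the last case it preserves the Busemann functions of that point. A non-elementary $\Gamma$ contains a loxodromic, and every loxodromic has an axis.

\subsection{Finding geodesic graphs}
We do not need geodesic triangulations. The following substitute is enough.

\begin{lem}\label{lem:model}
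Every compact subset of $M$ lies in a compact connected triangulated submanifold $P$ whose $1$-skeleton $G$ has this property. There is a compact geodesic graph $K$, homotopic to $G$ relative to the vertices of $G$, and a map $\psi:M-K\to M-G$ which is homotopic to the inclusion in the complement of these vertices.
\end{lem}

\begin{proof}
Start with any $P$ containing the compact set in its interior. About each vertex $v$ choose a small closed metric ball $B_v$, and as many radii in distinct directions as $v$ has edges. The ball and its radii form a tame cone. After a homeomorphism supported near the vertices, $G\cap B_v$ is the union of these radii.

The remaining arcs of $G$ are the central arcs of disjoint $1$-handles $T_e$ attached to the balls. Extend the radii slightly into $T_e$ and join their ends by a broken geodesic in its interior. Deleting loops gives an embedded arc $a_e$. Let $K$ be the union of the radii and these arcs.

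By Alexander duality, the inclusion of the annulus $\partial T_e-\partial a_e$ into $T_e-a_e$ is a homology equivalence. The annulus is a $K(\mathbb Z,1)$, so $T_e-a_e$ retracts onto it. Let $\psi$ be this retraction in each handle and the identity elsewhere.
\end{proof}

\begin{lem}\label{lem:extend}
Every compact geodesic graph $K$ lies in a peakless geodesic graph $W$ such that, for each $L$, only a compact part of $W$ meets essential loops of length at most $L$.
\end{lem}

\begin{proof}
At a lift $\tilde v$ of each vertex of $K$, choose finitely many rays whose directions are $\pi/8$-dense. If a ray ends in the limit set, replace it by a segment from $\tilde v$ to another point of $\Gamma\tilde v$, changing its direction by less than $\pi/8$. Let $W$ be the union of $K$ and the projections of these segments and rays.

By proper discontinuity off the limit set, each edge, segment or ray meets only finitely many translates of the others and of itself. Two geodesics meet in a connected set. So $W$ is a geodesic graph. Proper discontinuity also shows that $\inf_{\gamma\ne1}d(w,\gamma w)\to\infty$ as $w$ goes out a ray.

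Given $q\neq\tilde v$, extend $[q,\tilde v]$ beyond $\tilde v$. Some edge makes an angle at most $\pi/4$ with the extension, so $d(q,\cdot)$ increases along it. All points of $\tW$ that do not lie over vertices of $K$ are interior to geodesics in $\tW$.
\end{proof}

\section{Partial covers}

Let $Y$ be as in Theorem C.

\subsection{Preimages of balls}

\begin{lem}\label{lem:morse}
$Y$ is contractible, and so is each component of the preimage in $Y$ of an open ball of $X$.
\end{lem}

\begin{proof}
Let $Y_t$ be the preimage of the closed ball of radius $t$ about $q$. For small $t$, each component of $Y_t$ has the homotopy type of a graph. We show that, for $s\le t\le s'$ with $s,s'$ close to $t>0$, the space $Y_{s'}$ is obtained up to homotopy from $Y_s$ by attaching cells of dimension at most $1$. By compactness the same then holds for all $0<s<s'$. Hence the components of every $Y_t$ have the homotopy type of graphs and are $\pi_1$-injective in $Y$, which proves the lemma.

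Write $X-\{q\}=S^2\times(0,\infty)$. The graph $\tW$ meets level $t$ in finitely many points $w_j$. Choose small disjoint disks $D_j$ about them. For $s,s'$ close to $t$, the part of $\tW$ between levels $s$ and $s'$ consists of monotone strands which end at the $w_j$ and stay in $\inte D_j\times[s,s']$. Outside these cylinders the slab is a product missing $\tW$, and contributes nothing. The same is true of a cylinder that lifts homeomorphically.

It remains to consider a cylinder with $\tW$ removed. Its lower half is homotopy equivalent to its bottom, since the strands form a braid below level $t$, and adding boundary points to a manifold does not change its homotopy type. Likewise its upper half is homotopy equivalent to its top, a disk with $u$ punctures. The upper half is attached along an annulus which corresponds to the boundary of this disk. Since $W$ is peakless, $u\ge1$, so the effect is to attach $u-1$ one-cells. This description lifts to any cover.
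\end{proof}

It follows that each point of $\bY$ has arbitrarily small neighborhoods whose intersection with $Y$ is contractible. By induction over the skeleta of a fine triangulation we obtain:
\begin{enumerate}
\item[$(*)$] a map of a compact polyhedron to $\bY$ can be approximated by homotopic maps into $Y$. The same holds equivariantly for a polyhedron with a free cocompact action.
\end{enumerate}

Let $U$ be a star ball about $x$. A geodesic in $U$ ending at $x$ stays in $\tW$ once it has met $\tW$. It therefore lifts, uniquely, from any starting point in a completed component over $U$. Thus $d(z,\hat x)=d(pz,x)$ for $z$ in that component, where $\hat x$ is its point over $x$. This shows that the metric induces the topology of $\bY$ and is complete.

\subsection{The curvature at branch points}

\begin{lem}\label{lem:local}
Let $D$ be a compact convex subset of a star ball $U$, and let $\hat D$ be its preimage in a completed component over $U$, with its own length metric. Suppose that either
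\begin{enumerate}
\item[(i)] $U$ is centered at an interior point of an edge and $D$ meets $\tW$, or
\item[(ii)] $U$ is centered at a vertex $v$ and $D$ is a closed ball about $v$.
\end{enumerate}
Then $\hat D$ is $\cat(0)$.
\end{lem}

\begin{proof}
Let $E\subset\hat D$ be the segment over $D\cap\tW$ in case (i), and the point over $v$ in case (ii). The space $\hat D$ is complete. In case (i), $\hat D-E$ covers $D-\tW$ and is locally $\cat(0)$. We treat the two cases together, assuming (i) when proving (ii). So $\hat D-E$ is locally $\cat(0)$ in case (ii) as well.

Call a local geodesic in $\hat D-E$ \emph{regular}. We use continuation \cite[II.4.3]{BH}. If the endpoints of a regular path move slightly, there is a unique nearby regular path with the new endpoints. It moves no more than the endpoints do, and it is no longer than any nearby path joining them. By completeness, this process continues as long as the paths stay a definite distance from $E$.

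\smallskip\noindent\emph{Fans.}
Let $o\in E$. Each $z\in\hat D$ is joined to $o$ by a unique geodesic, the lift of $[pz,po]$, and this geodesic depends continuously on $z$. Regular paths and geodesics in $\hat D$ project to broken geodesics; in case (ii) this follows locally from the description of geodesics in case (i).

Let $\gamma$ be such a path, missing $o$ and parametrized by length. Put $\rho(s)=d(o,\gamma(s))$. Choose a nondecreasing function $\theta$ so that $(\rho,\theta)$ has unit speed in polar coordinates. Give
\[\Phi=\{(s,t):0\le t\le\rho(s)\}\]
the pseudometric $dt^2+t^2d\theta(s)^2$. This is Alexandrov's development. It is a limit of chains of Euclidean triangles glued along radial sides, so it is $\cat(0)$.

Map the radii of $\Phi$ to the geodesics $[o,\gamma(s)]$. By the $\cat(0)$ inequality in $X$, this map does not increase lengths. It preserves the length of the outer curve. The outer curve is therefore a local geodesic of $\Phi$, hence a geodesic. We conclude:
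\begin{enumerate}
\item[(a)] Every geodesic triangle with a vertex in $E$ satisfies the $\cat(0)$ inequality.
\item[(b)] A regular path from $x$ to $y$ has length $\ell<d(o,x)+d(o,y)$. Its projection to the space of directions at $po$ has length at most the total variation of $\theta$. This is at most the angle opposite $\ell$ in the Euclidean triangle with sides $d(o,x),d(o,y),\ell$.
\end{enumerate}

\smallskip\noindent\emph{Two points are joined by at most one regular path.}
In case (i), regular paths are lifts of geodesics of $X$, so this is clear. In case (ii), let $\gamma_1,\gamma_2$ be regular paths from $x$ to $y$, of lengths $\ell_1,\ell_2$. Contract $x$ and $y$ radially toward $o$ by a factor $\lambda$ decreasing from $1$, and continue the paths to $\gamma_j^\lambda$. Radial contraction by a factor $\mu$ multiplies lengths by at most $\mu$. So $\gamma_j^\lambda$ has length at most $\lambda\ell_j$. By (b) it stays at distance at least a fixed multiple of $\lambda$ from $o$, and hence exists for all $\lambda>0$.

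Again by (b), the directions at $v$ of the loop $\gamma_1^\lambda\cup\gamma_2^\lambda$ form a closed curve of length at most a constant $c<2\pi$. In a $\cat(1)$ space such a curve lies in a ball of radius $c/4$. So there are a point $q$ close to $v$, an angle $\beta<\pi/2$, and a sequence $\lambda\to0$ along which all points $z$ of the projected loops satisfy $\angle_v(q,z)\le\beta$.

All points $z\ne v$ sufficiently near $v$ with $\angle_v(q,z)\le\beta$ satisfy $d(q,z)<d(q,v)$. To see this, suppose $z_n\to v$ are such points. Extend the segments $[v,z_n]$ to unit length and pass to a limit segment. By the first variation formula, the limit enters the open ball $B(q,d(q,v))$. Hence so do the extended segments for large $n$, at a fixed distance from $v$. Convexity then puts $z_n$ in that ball.

Thus, for some $\lambda$, the loop projects into the interior of a closed ball $D'\subset D$ which misses $v$. By Lemma \ref{lem:morse} and $(*)$, it is null-homotopic in the preimage of $D'$. The components of this preimage are complete and, by case (i), locally $\cat(0)$. Homotopic local geodesics in such a space coincide. So $\gamma_1^\lambda=\gamma_2^\lambda$, and $\gamma_1=\gamma_2$ by uniqueness of continuation.

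\smallskip\noindent\emph{Geodesics exist.}
Put $e=\min_{o\in E}(d(x,o)+d(o,y))$. If $d(x,y)=e$, there is a geodesic from $x$ to $y$ through $E$. Otherwise take a path of length less than $e$, and continue regular paths from $x$ to a point moving along it. Each of these paths, followed by the remainder of the given path, is no longer than the given path. So they stay a definite distance from $E$. We obtain a regular path from $x$ to $y$ no longer than the given one. By uniqueness, it is a geodesic.

\smallskip\noindent\emph{Triangles.}
Consider a triangle with vertex $z$ and opposite side $[x,y]$. Suppose some geodesic from $z$ to a point of $[x,y]$ meets $E$. Cutting along it gives two triangles, each with a side meeting $E$. Cutting once more gives triangles with a vertex in $E$, and we conclude by (a) and Alexandrov's gluing lemma \cite[II.4.10]{BH}. Otherwise all these geodesics are regular. They vary continuously, by uniqueness and continuation, so the patchwork lemma \cite[II.4.9]{BH} applies.
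\end{proof}

\begin{proof}[Proof of Theorem C]
$Y$ is contractible by Lemma \ref{lem:morse}. The complete length space $\bY$ is simply connected by $(*)$ and locally $\cat(0)$ by Lemma \ref{lem:local}. Apply the Cartan--Hadamard theorem.
\end{proof}

\part{Straight surfaces in drilled spaces}

\section{Introduction to Part 2}

Let $Y$ be as in Theorem C. The \emph{depth} of a point of $\bY$ is its distance from the set of branch points. If $x$ has depth greater than $t$, then $p$ maps $B(x,t)$ isometrically onto a ball of $X$.

Let $\Sigma$ be a closed orientable surface of positive genus, possibly with finitely many punctures. Suppose that its fundamental group $\pi$, with the punctures removed, acts freely on $Y$, covering elements of $\Gamma$. Then $\pi$ acts on $\bY$ by isometries that preserve depth. A \emph{straight surface} is an equivariant map $f:\tS\to\bY$ of the following kind.
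\begin{itemize}
\item If there are punctures, take an ideal triangulation, and add the ideal vertices to the universal cover $\tS$. Each vertex is sent to a point fixed by its stabilizer.
\item If there are none, take a triangulation with one vertex, having an essential simple loop $\alpha$ as an edge. A vertex $\tilde v$ is sent to a point $y$ with $d(y,\alpha y)\le\tau(\alpha)+1$. Here $\tau(\alpha)$ is the infimum of the displacement of $\alpha$.
\end{itemize}
In both cases edges are sent to geodesics, and each triangle is coned geodesically from one of its vertices. We often identify edges and vertices with their images. Let $N$ be an upper bound for the number of triangles in $\Sigma$. All constants in this part depend only on $\delta$ and $N$.

\begin{thm}\label{thm:short}
There is $L$ such that, if a point $x$ on a straight surface has depth greater than $L$, then $d(x,gx)\le L$ for some $g\in\pi-\{1\}$.
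\end{thm}

\begin{thm}\label{thm:cross}
There is $R$ with the following property. Let $\Sigma$ be closed of genus at least $2$, and let $\alpha$ be an essential simple loop which covers the identity of $X$. Then some $g\in\pi$, represented by a loop that cannot be homotoped off $\alpha$, preserves a component of the set of points of depth less than $R$.
\end{thm}

The space $\bY$ need not be hyperbolic, since flat strips of $X$ may unfold into flat planes. We therefore work in a hyperbolic graph which agrees with $\bY$ near deep points. It is similar in spirit to the hyperbolic models of \cite{PSZ}.

\section{A hyperbolic graph}

Call a point \emph{clean} if its depth exceeds $30\delta$.

\begin{lem}\label{lem:slim}
A clean point on one side of a geodesic triangle in $\bY$ is within $3\delta$ of the union of the other two sides.
\end{lem}

\begin{proof}
Let $z\in[a,b]$ be clean and let $c$ be the third vertex. For a point $u$, let $u_s$ be the point of $[z,u]$ at distance $\min(s,d(z,u))$ from $z$, and put $u'=u_{20\delta}$. The triangle $a'b'c'$ is $\delta$-slim, so we may assume $d(z,[a',c'])\le\delta$.

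Let $s\ge20\delta$ and suppose that $d(z,m)\le4\delta$ for some $m\in[a_s,c_s]$. By convexity of the metric, $a'$ is within $4\delta$ of a point $a''\in[m,a_s]$. If $a'=a_s$, take $a''=a'$. Choose $c''$ in the same way. The quadrilateral $a'a''c''c'$ lies in $B(z,30\delta)$, so it is $2\delta$-slim. Each of its two short sides is either a point of $[a'',c'']$ or at least $16\delta$ from $z$. Hence $d(z,[a_s,c_s])\le3\delta$.

So the continuous function $s\mapsto d(z,[a_s,c_s])$, which starts at a value at most $\delta$, takes no value in $(3\delta,4\delta]$. It follows that $d(z,[a,c])\le3\delta$.
\end{proof}

Let $\cG$ be the graph with vertex set $\bY$ in which $a$ and $b$ are adjacent if $d(a,b)\le1$ or if $[a,b]$ contains no clean point. The group $\pi$ acts on $\cG$. If $t$ is an integer and $x$ has depth greater than $t+30\delta$, then
\begin{equation}\label{eq:balls}
d_\cG(x,a)\le t\quad\Longleftrightarrow\quad d(x,a)\le t,
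\end{equation}
since a path of at most $t$ edges from $x$ can use only edges of the first kind.

\begin{lem}\label{lem:graph}
For some $k=k(\delta)$, the graph $\cG$ is $k$-hyperbolic, and each geodesic $[a,b]$ of $\bY$ is within Hausdorff distance $k$ in $\cG$ of every $\cG$-geodesic from $a$ to $b$.
\end{lem}

\begin{proof}
Bowditch's criterion \cite[Proposition 3.1]{Bow2} gives exactly this conclusion for a family of connected subgraphs joining all pairs of vertices, under two hypotheses. The subgraph joining adjacent vertices must have diameter at most $h$, and triangles formed from the family must be $h$-slim. The resulting constant depends only on $h$.

Take the subgraphs spanned by the geodesics of $\bY$. The first hypothesis holds with $h=1$. Every point of $[a,b]$ is within $\cG$-distance $2$ of $a$ or of a clean point of $[a,b]$. So Lemma \ref{lem:slim} gives the second with $h=3\delta+3$.
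\end{proof}

\section{Chains of triangles}

\subsection{Following a surface past a deep point}

\begin{lem}\label{lem:chain}
Given $r_0$, there are $r\ge r_0$ and $L_0$ with the following property. Let $f$ be a straight surface and let $x$ have depth greater than $2L_0$. Let $\cT$ be a set of triangles of $\tS$ such that $d(x,gx)>L_0$ whenever $g\ne1$ and $g\cT\cap\cT\ne\emptyset$. Let $e_0$ be a side of $\Delta_1\in\cT$ passing within $r_0$ of $x$.

Then there are distinct triangles $\Delta_1,\dots,\Delta_n\in\cT$ and edges $e_0,\dots,e_n$ passing within $r$ of $x$, such that $e_{i-1}$ and $e_i$ are different sides of $\Delta_i$. The triangle on the other side of $e_n$ is either outside $\cT$ or one of $\Delta_1,\dots,\Delta_{n-1}$.
\end{lem}

\begin{proof}
We take $L_0$ to be an integer larger than $r$ and $30\delta$. By \eqref{eq:balls} we may then measure all distances in $\cG$. Let $(a|b)$ be the Gromov product at $x$. For a suitable $\epsilon=\epsilon(k)>0$, the usual chain construction \cite[III.H.3.21]{BH} gives a symmetric function $\rho$ which satisfies the triangle inequality and
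\[\tfrac12e^{-\epsilon(a|b)}\le\rho(a,b)\le e^{-\epsilon(a|b)}.\]
Give an edge with endpoints $a,b$ the weight $w=\rho(a,b)$. Up to constant factors, the weight of $e$ is $e^{-\epsilon d_\cG(x,e)}$.

Choose equivariantly a center for each triangle, at bounded distance from all three sides. If the center of $\Delta$ is at distance $T$ from $x$, then two of its vertices have Gromov product at least $T$ minus a constant. So the least weight $m(\Delta)$ of a side satisfies $m(\Delta)\le Ce^{-\epsilon T}$.

Having entered $\Delta_i$ through $e_{i-1}$, leave through the heavier of the other two sides. The triangle inequality gives
\begin{equation}\label{eq:loss}
w(e_i)\ge\max\{\tfrac12w(e_{i-1}),\ w(e_{i-1})-m(\Delta_i)\}.
\end{equation}
Stop when the next triangle is outside $\cT$ or has already been visited.

We have $w(e_0)\ge w_0$ for a positive constant $w_0$ depending on $r_0$. Put $w_*=2^{-N-1}w_0$. Choose $r\ge r_0$ so that edges of weight at least $w_*$ pass within $r$ of $x$, and require $L_0>2(r+k)+1$.

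Consider the triangles of $\cT$ having a side within $r$ of $x$. At most $N$ of them have center within $L_0/2$ of $x$. Indeed, two such triangles in the same orbit would give $d_\cG(x,gx)\le L_0$.

Next fix a triangle $\Delta$ and one of its sides $e$. Consider the elements $g$ such that $g\Delta\in\cT$ and $ge$ passes within $r$ of $x$. The points $g^{-1}x$ are pairwise more than $L_0$ apart, and lie within $r+k$ of a fixed $\cG$-geodesic segment. So there are finitely many of them, and at most $2(T+r+k)+1$ lie within $T$ of the center of $\Delta$. Hence we are considering finitely many triangles, and for $T\ge L_0/2$ at most $15NT$ of them have center within $T$ of $x$.

It follows that the sum of $m(\Delta)$ over those triangles whose center is farther than $L_0/2$ from $x$ is less than $w_*$, if $L_0$ is large enough. Use the first bound in \eqref{eq:loss} for the at most $N$ near triangles and the second for the others. By induction on $i$,
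\[w(e_i)\ge2^{-N}w_0-w_*=w_*.\]
So all the $e_i$ pass within $r$ of $x$, and the process stops by finiteness.
\end{proof}

\begin{lem}\label{lem:vertex}
Suppose $\Sigma$ has no punctures. If two different edges of one lift of $\alpha$ pass within $r$ of $x$, then a vertex lies within $3r+1$ of $x$. This happens whenever the chain of Lemma \ref{lem:chain} returns to an earlier triangle.
\end{lem}

\begin{proof}
We may assume that the edges are $[y,\alpha y]$ and $[\alpha^jy,\alpha^{j+1}y]$ with $j>0$. Let $\ell$ be their length, and let $a,b$ be points on them within $r$ of $x$. Put $s=d(a,\alpha y)$ and $t=d(b,\alpha^jy)$. Then
\[\ell-1\le\tau(\alpha)\le\tau(\alpha^j)\le d(a,\alpha^ja)\le2r+|\ell-s-t|.\]
So $s+t$ or $(\ell-s)+(\ell-t)$ is at most $2r+1$. This proves the first statement.

A returning chain contains a simple cycle of the dual graph. This cycle encloses a vertex of $\tS$. The lift of $\alpha$ through that vertex is a proper line, so it crosses the cycle in two different edges.
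\end{proof}

\subsection{The proofs of Theorems \ref{thm:short} and \ref{thm:cross}}

\begin{proof}[Proof of Theorem \ref{thm:short}]
Take $r$ and $L_0$ for $r_0=3\delta$, and let $L$ be much larger than both. Suppose that $d(x,gx)>L$ for all $g\ne1$. The point $x$ lies on a geodesic from a vertex of a triangle to a point of the opposite side. By Lemma \ref{lem:slim}, it is within $3\delta$ of an edge. Apply Lemma \ref{lem:chain} with $\cT$ the set of all triangles. The chain must return to an earlier triangle. If there are punctures, this is impossible because the dual graph is a tree.

Otherwise Lemma \ref{lem:vertex} gives a vertex $u$ within $3r+1$ of $x$. The edge of the lift of $\alpha$ leaving $u$ has length more than $L-6r-2$. Choose $x'$ on it at distance $3r+2$ from $u$. The same argument at $x'$ gives a vertex $u'$ within $3r+1$ of $x'$. Then $u'=gu$ with $g\neq1$, and $d(x,gx)\le12r+5$, a contradiction.
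\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cross}]
Choose $y'$ with $d(y',\alpha y')\le\tau(\alpha)+1$. The geodesic $[y',\alpha y']$ projects to a loop in $X$, so it contains a branch point $y$. Moreover $d(y,\alpha y)\le d(y',\alpha y')$. Form a straight surface with $f(\tilde v)=y$. All its vertices have depth zero.

Let $\cU$ be the component containing $y$ of the set of points of depth less than $R$, and let $G$ be its stabilizer in $\pi$. Suppose that every element of $G$ can be homotoped off $\alpha$. Then every element of $G$ is elliptic on the tree dual to the lifts of $\alpha$. So $G$ fixes a vertex of this tree, or is an increasing union of subgroups of edge stabilizers. In the latter case it is cyclic, and again fixes a vertex.

Let $\tilde\alpha$ be the lift of $\alpha$ through $\tilde v$. Let $H\subset\tS$ be the half-plane bounded by $\tilde\alpha$ on the side away from the fixed vertex. Elements of $G$ preserve distance from that vertex. Hence, for $g\in G$,
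\begin{itemize}
\item $g\tilde v\notin\inte H$, and
\item $gH$ and $H$ have disjoint interiors unless $g\in\langle\alpha\rangle$.
\end{itemize}

Take a triangle in $H$ with a side on $\tilde\alpha$ ending at $\tilde v$. Its third vertex $g\tilde v$ lies in $\inte H$, since no other edge is homotopic to a power of $\alpha$. Thus $gy\notin\cU$. So the edge $[y,gy]$ has a first point $x$ of depth $R/2$, and $B(x,R/2)\subset\cU$.

Let $\cT$ be the set of triangles in $H$. Suppose that $d(x,g'x)<R/2$ and $g'\cT\cap\cT\neq\emptyset$. Then $g'\in G$, so $g'\in\langle\alpha\rangle$ and $g'$ covers the identity of $X$. As $p$ is injective on $B(x,R/2)$, we get $g'x=x$ and $g'=1$. So Lemma \ref{lem:chain} applies when $R$ is large.

There is no vertex within distance less than $R/2$ of $x$. By Lemma \ref{lem:vertex}, the chain starting at $[y,gy]$ cannot return to an earlier triangle. It therefore leaves $H$ through an edge of $\tilde\alpha$, which passes within a bounded distance of $x$. Apply Lemma \ref{lem:chain} again, starting from this edge and going into $H$. The new chain must leave $H$ through a different edge of $\tilde\alpha$. For large $R$ this contradicts Lemma \ref{lem:vertex}.
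\end{proof}

\part{The proof of tameness}

\section{Outline of the proofs}

The argument has four steps.
\begin{description}
\item[Step 1] Given a peakless graph $W$, we build a partial cover of $M$ which agrees with $M$ on a large neighborhood of $W$. A further cover has fundamental group $\Gamma$ and a core containing the compact part of $W$.
\item[Step 2] We straighten the boundary of this core. Theorem \ref{thm:short} shows that its projection to $M$ avoids the compact part of $W$.
\item[Step 3] We replace the singular surface by an embedded one and show that it bounds a core. This proves Theorem A.
\item[Step 4] Theorem \ref{thm:cross} shows that the region between two large cores is a product. This proves Theorem B.
\end{description}

Besides the loop theorem, the Poincar\'e conjecture and the characteristic submanifold theory of \cite{JS,Jo}, we use the following results. We write $\chi_-$ for the sum of $\max(0,-\chi)$ over the components of a surface.
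\begin{enumerate}
\item[(T1)] \cite{Tu} An open $P^2$-irreducible $3$-manifold is tame if and only if each component of the complement of each compact polyhedron has finitely generated fundamental group.
\item[(T2)] \cite{Sc,Mc} A $3$-manifold with finitely generated fundamental group contains a compact submanifold whose inclusion is a $\pi_1$-isomorphism. It may be chosen to meet the boundary in any prescribed compact subsurface.
\item[(T3)] (Simon's conjecture; \cite{Si}, and Long--Reid in \cite[\S9]{Ca}.) A cover with finitely generated fundamental group of a compact orientable irreducible $3$-manifold has tame interior.
\item[(T4)] \cite[Corollary 6.18]{Ga} In a compact oriented $3$-manifold, a homology class represented by a singular closed surface is represented by an embedded one with no larger $\chi_-$.
\item[(T5)] Fundamental groups of compact orientable irreducible $3$-manifolds with boundary are residually finite, hence Hopfian \cite{He2}. Centralizers of their elements are finitely generated \cite[Chapter VI]{JS}.
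\item[(T6)] A map of spaces which is a homology equivalence induces isomorphisms on the quotients of $\pi_1$ by the terms of the lower central series \cite{St}. Two elements of a closed orientable surface group which are conjugate in all nilpotent quotients are conjugate \cite{Pa}.
\end{enumerate}

By (T1), it suffices to prove Theorem B for the orientation cover. We first dispose of elementary groups.

\begin{lem}
If $\Gamma$ is elementary, then $M$ is tame.
\end{lem}

\begin{proof}
Let $K\subset M$ be a compact polyhedron. We show that the loops in each component of $M-K$ can be homotoped, within $M-K$, into a fixed compact polyhedron. Then (T1) applies.

If $\Gamma$ is trivial or loxodromic, choose a ball or a tube about the axis whose interior contains the preimage of $K$. Geodesic retraction onto it gives the required homotopy.

If $\Gamma$ is parabolic, choose invariant horoballs $D_0\subset D_1$. We take $D_0$ closed and disjoint from the preimage of $K$, and $D_1$ containing that preimage in its interior. Let $t$ be the difference of their levels. First retract $M-K$ into $D_1/\Gamma$. Then move each point $x$ toward the fixed point by the distance $\min\{d(x,K)/2,\,d(x,D_0/\Gamma)\}$. This homotopy avoids $K$, and every point ends in $D_0/\Gamma$ or within $3t$ of $K$.

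A slightly larger open horoball $D_0'$ is still disjoint from the preimage of $K$. Choose a compact connected polyhedron in $D_0'/\Gamma$ which carries $\Gamma$ and contains all points of $D_0/\Gamma$ within $3t$ of $K$. Any arc in $D_0/\Gamma$ with endpoints in this polyhedron can be homotoped into it within $D_0'/\Gamma$.
\end{proof}

Theorem A for elementary groups follows. From now on, $M$ is open and oriented, and $\Gamma$ is non-elementary.

\section{The proof of Theorem A}

A singular closed oriented surface in $M$ \emph{encloses} a connected set if it avoids the set and bounds a $3$-chain with multiplicity one along it. The main step is the following.

\begin{prop}\label{prop:enclose}
Let $K$ be a compact geodesic graph with $\pi_1(K)\to\Gamma$ onto. Then $K$ is enclosed by a singular surface with $\chi_-=-2\chi(\Gamma)$.
\end{prop}

Let $W\supset K$ be given by Lemma \ref{lem:extend}, and let $n$ be the number of its rays. Enlarge $K$ so that $W-K$ consists of $n$ open rays. Let $\widetilde K\subset X$ be the preimage of $K$. Let $L$ be the constant of Theorem \ref{thm:short} for
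\[N=-4\chi(\Gamma)+2n+2(b_2(\Gamma)+1).\]

\subsection{Choosing a partial cover}

For $\gamma\in\Gamma-\{1\}$, consider the convex set $T_\gamma=\{x\in X:d(x,\gamma x)\le L\}$.

\begin{lem}\label{lem:cusp}
There is a compact set $B\subset M$, with preimage $\widetilde B$, with the following property. If $T_\gamma$ meets $\widetilde K$, then every geodesic segment in $T_\gamma$ with endpoints on $\tW$ either lies in $\widetilde B$, or can be moved into $\widetilde B$ by homotoping one subsegment in $X-\tW$, relative to its endpoints.
\end{lem}

\begin{proof}
Only finitely many conjugacy classes of $\gamma$ occur, so fix one. If $\gamma$ is loxodromic, $T_\gamma$ lies within a bounded distance of its axis, and we put the image of $T_\gamma$ in $B$.

Suppose $\gamma$ is parabolic, with fixed point $\xi$. Its centralizer $C_\gamma$ consists of parabolics fixing $\xi$, so it preserves a Busemann function $b$ that decreases toward $\xi$. By Lemma \ref{lem:extend}, $T_\gamma\cap\tW$ lies over a compact subset of $W$. Only finitely many conjugates of $\gamma$ have displacement at most $L$ somewhere on a given compact subset of $X$. Hence $T_\gamma\cap\tW$ is $C_\gamma$-cocompact, and $|b|\le c$ on it for some $c$.

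The convex set $D=T_\gamma\cap\{b\le-c-1\}$ misses $\tW$. A segment $\sigma$ as in the statement lies within a bounded distance of the rays from its endpoints to $\xi$. So $\sigma-D$ lies within a bounded distance of these endpoints. The endpoints of the subsegment $\sigma\cap D$ therefore lie in a fixed $C_\gamma$-cocompact subset of $D$. Since $C_\gamma$ is finitely generated, this subset lies in a path connected $C_\gamma$-cocompact subset of $D$. We can homotope $\sigma\cap D$ into it within $D$. Put the images of all these cocompact sets in $B$.
\end{proof}

Enlarge $B$ so that $\widetilde B$ contains the $(L+1)$-neighborhood of $\widetilde K$, and the $3\delta$-neighborhood of the axis $A$ of a loxodromic $\gamma_0$.

Let $J$ be a regular neighborhood of $W$. Choose connected open sets $O_1\subset O$ containing $W\cup B$, each the interior of the union of $J$ and a compact polyhedron. Since $\Gamma$ is finitely presented, we can arrange that the kernel of $\pi_1(O_1)\to\Gamma$ dies in $\pi_1(O)$.

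Take the cover of $M-W$ corresponding to the image of $\pi_1(O-W)$. The set $O-W$ lifts homeomorphically to it. Glue $W$ back into this lift. The result is a partial cover $Z$ of $M$ which contains a copy of $O$, and $\pi_1(Z-W)$ is finitely generated.

The universal cover $\tZ$ is a partial cover of $X$. By Theorem C it is contractible, and its completion $\bZ$ is $\cat(0)$. The image of $\pi_1(O_1)$ in $\pi_1(Z)$ maps isomorphically to $\Gamma$, and we identify it with $\Gamma$. Thus
\[\pi_1(Z)=\Pi\rtimes\Gamma,\]
where $\Pi$ covers the identity of $X$. The preimage $\widetilde O_1\subset X$ of $O_1$ has a $\Gamma$-equivariant lift $s:\widetilde O_1\to\tZ$. The sets $hs(\widetilde O_1)$, for $h\in\Pi$, are disjoint. The preimage of $W$ in $\tZ$ is the union of the sets $hs(\tW)$.

Put $\hat Z=\tZ/\Gamma$. It contains copies $K_0\subset W_0$ of $K\subset W$, coming from $s$.

\begin{lem}\label{lem:malnormal}
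Let $h\in\Pi-\{1\}$.
\begin{enumerate}
\item[(i)] If $z\in hs(\widetilde K)$ and $\gamma\in\Gamma-\{1\}$, then $d(z,\gamma z)>L$ in $\bZ$.
\item[(ii)] The image of $hs(\widetilde K)$ in $\hat Z$ is not compact.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $z=hs(x)$ and suppose $d(z,\gamma z)\le L$. Then $d(x,\gamma x)\le L$. The segment $[x,\gamma x]$ lies in $\widetilde B$, so $d(s(x),\gamma s(x))\le L$. By convexity of displacement, the geodesic $[s(x),z]$ projects into $T_\gamma$.

Its projection is a closed curve, so the geodesic contains a branch point. The part up to the first branch point projects to a segment as in Lemma \ref{lem:cusp}. Homotopies in $X-\tW$ lift to $\tZ$. So the lift of that segment starting at $s(x)$ ends in $s(\tW)$, and not at a branch point. This is a contradiction.

(ii) Otherwise $\gamma_0^m\in h\Gamma h^{-1}$ for some $m>0$. Projecting to $\Gamma$ shows that $h$ commutes with $\gamma_0^m$. Then $s(A)$ and $hs(A)$ are axes of $\gamma_0^m$ in $\bZ$, so they bound a flat strip. The $3\delta$-neighborhood of $s(A)$ is isometric to that of $A$, and flat strips in $X$ have width at most $\delta$. Therefore $hs(A)\subset s(\widetilde O_1)$, which forces $h=1$.
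\end{proof}

\subsection{A core in the cover}

Truncate the rays of $W$ a little beyond $K$, obtaining a compact graph $W_c$. Let $J_c$ be the corresponding part of $J$. It is cut off by $n$ meridian disks.

Apply (T2) to $Z-\inte J$, with the boundary subsurface $J_c\cap\partial J$, and add $J_c$. We obtain a compact $\Omega\subset Z$ with $\Omega\cap J=J_c$, such that both $\Omega\to Z$ and $\Omega-W\to Z-W$ are $\pi_1$-isomorphisms. Since $Z$ is aspherical, we may take $\Omega$ irreducible. Let $\hat\Omega\subset\hat Z$ be its preimage. By van Kampen's theorem,
\[\pi_1(\hat\Omega-W_0)\cong\pi_1(\hat Z-W_0).\]

This group is finitely generated. If $n=0$, this is immediate from (T3), since $W_0$ is a compact graph in the interior of $\hat\Omega$. If $n>0$, double $\Omega$ along the $n$ disks, and take the cover corresponding to the image of the fundamental group of the doubled graph $W_c$. By (T3), the complement of the compact lift of this graph has finitely generated fundamental group. The cover consists of the double of $\hat\Omega$ along $n$ disks, with further pieces attached along other disks. So this group retracts onto $\pi_1(\hat\Omega-W_0)$.

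We can now apply (T2) to $\hat Z$ in the same way. We get a core $Q$ of $\hat Z$ which meets $W_0$ in the copy of $W_c$, with $\pi_1(Q-W_0)\cong\pi_1(\hat Z-W_0)$. The surface $\partial Q$ meets $W_0$ in $n$ points. It has no spherical components, it has at most $b_2(\Gamma)+1$ components, and $\chi(\partial Q)=2\chi(\Gamma)$. So its components, punctured at $W_0$, have triangulations as in Part 2 with at most $N$ triangles.

The surface $\partial Q-W_0$ is $\pi_1$-injective in $\hat Z-W_0$. Indeed, $W_c$ is connected and carries $\pi_1(Q)$. So a properly embedded disk in $Q-W_c$ must cut off a simply connected piece disjoint from $W_c$, and its boundary is inessential in $\partial Q-W_0$.

\subsection{Straightening the boundary}

\begin{proof}[Proof of Proposition \ref{prop:enclose}]
Let $Y$ be the universal cover of $\hat Z-W_0$, which is also that of $\tZ-s(\tW)$. It is a partial cover of $X$. For each component of $\partial Q-W_0$, choose a straight surface $f$ in $\bY$. At a puncture, use the branch point determined by the corresponding point of $\partial Q\cap W_0$.

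We claim that $f$ misses the part of $Y$ lying over $\widetilde K$. Suppose a point $x$ of its image lies there. Its image $z\in\tZ$ belongs to $hs(\widetilde K)$ for some $h\ne1$. The ball of radius $L+1$ about $px$ lifts to $\tZ$ by $hs$, and this lift misses $s(\tW)$. So $x$ has depth greater than $L$.

Theorem \ref{thm:short} gives $g\neq1$ with $d(x,gx)\le L$. Let $\gamma$ be the image of $g$ in $\pi_1(\hat Z)=\Gamma$. Since $p$ is injective on the ball just described, $\gamma\ne1$. But $d(z,\gamma z)\le L$, contradicting Lemma \ref{lem:malnormal}(i). This proves the claim.

Using $(*)$, push $f$ equivariantly into $Y$. Near the punctures, make it agree with the lift of the inclusion. We obtain a map $F:\partial Q\to\hat Z$ which misses the entire preimage of $K$. As $Y$ is contractible, $F$ is homotopic to the inclusion relative to small disks about the punctures, by a homotopy which elsewhere misses $W_0$.

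Thus $F$ bounds a $3$-chain with multiplicity one along $K_0$. Every other component of the preimage of $K$ is noncompact, by Lemma \ref{lem:malnormal}(ii), and is missed by $F$. The multiplicity along it is therefore zero. So the projection of $F$ to $M$ encloses $K$.
\end{proof}

\subsection{Recognizing cores}

\begin{lem}\label{lem:core}
Let $\Omega\subset M$ be a compact connected submanifold containing a core. Suppose that no component of $M-\Omega$ is relatively compact and that $\chi(\Omega)\ge\chi(\Gamma)$. Then $\Omega$ is a core.
\end{lem}

\begin{proof}
Call a group $G=A_1*\dots*A_m*F_s$ with a homomorphism to $\Gamma$ \emph{admissible} if $F_s$ is free of finite rank and each $A_j$ is finitely generated, noncyclic, freely indecomposable and injected into $\Gamma$. Then
\[1-\chi(G)=s+\sum_j(1-\chi(A_j)),\]
and every term of the sum is at least $1$.

Suppose that $G\to\Gamma$ has a section. By Kurosh's theorem, each noncyclic indecomposable free factor of $\Gamma$ is carried into a conjugate of some $A_j$. That $A_j$ then maps isomorphically onto a conjugate of the factor. Killing these factors of $\Gamma$ kills the images of all the $A_j$, so $s$ is at least the rank of the remaining free group. Hence
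\begin{equation}\label{eq:rank}
-\chi(G)\ge-\chi(\Gamma),\quad\text{with equality only if }G\cong\Gamma.
\end{equation}

We claim that, for every compact connected submanifold $P\subset M$, the map $\pi_1(P)\to\Gamma$ factors through an admissible $G$ with $-\chi(G)\le\frac12\chi_-(\partial P)$. We use induction on the sum of the squares of the genera of the components of $\partial P$.
\begin{itemize}
\item If $\partial P$ has no compressing disk in $M$, take $G=\pi_1(P)$.
\item If it has one outside $P$, attach a $2$-handle and use induction.
\item Suppose there is one inside $P$, on a component of genus at least two. Cutting along it lowers $\chi_-$ by $2$. Take the free product of the groups given by induction, with a factor $\mathbb Z$ added if the disk does not separate.
\item Suppose there is one inside $P$, on a torus. Cutting along it produces a sphere, which bounds a ball. If the ball contains the cut manifold, take $G=\mathbb Z$. Otherwise it contains the removed handle, and we apply induction to the union of the ball and the cut manifold.
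\end{itemize}

The hypotheses imply that $\Omega$ is irreducible. Cut it along disks into balls and pieces $P_j$ whose boundaries are incompressible in $P_j$. If $\pi_1(P_j)$ injects into $\Gamma$, put $G_j=\pi_1(P_j)$. Otherwise $\partial P_j$ has a compressing disk outside $P_j$. If this disk is attached to a component of genus at least two, the claim gives an admissible $G_j$ with $-\chi(G_j)<-\chi(P_j)$. If it is attached to a torus, the resulting sphere bounds a ball. This ball contains $P_j$, since the other side contains a component of $M-\Omega$. Then $G_j=1$ gives the same strict inequality.

Reassembling, $\pi_1(\Omega)\to\Gamma$ factors through an admissible $G$ with $-\chi(G)\le-\chi(\Omega)$. The inequality is strict unless every $\pi_1(P_j)$ injects, in which case $G=\pi_1(\Omega)$. The core inside $\Omega$ provides a section. So \eqref{eq:rank} gives $\pi_1(\Omega)\cong\Gamma$. As $\Gamma$ is Hopfian, the surjection $\pi_1(\Omega)\to\Gamma$ is an isomorphism. Both spaces are aspherical, so $\Omega$ is a core.
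\end{proof}

\begin{proof}[Proof of Theorem A]
Enlarge the given compact set to contain a core, and take $P,G,K,\psi$ from Lemma \ref{lem:model}. Apply Proposition \ref{prop:enclose} to $K$ and compose with $\psi$. This gives a singular surface enclosing $G$, with $\chi_-=-2\chi(\Gamma)$. By (T4), applied in a compact submanifold of $M-G$, there is an embedded surface $S$ enclosing $G$ with no larger $\chi_-$.

The surface $S$ meets the triangles of $P$ in circles. Surger it along innermost disks and discard the components inside tetrahedra. This makes $S$ disjoint from $P$, without increasing $\chi_-$ or changing its class in $M-G$.

The component of $M-S$ containing $P$ has multiplicity one, so it has compact closure. Add to this closure its relatively compact complementary components. The result $\Omega$ satisfies $\partial\Omega\subset S$, and so $\chi(\Omega)\ge\chi(\Gamma)$. By Lemma \ref{lem:core}, it is a core.

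For nested cores $C_0\subset\inte C$, excision and duality show that each component of $C-\inte C_0$ is a homology cobordism between a component of $\partial C_0$ and a component of $\partial C$. These have the same genus, which gives the last statement.
\end{proof}

\section{The proof of Theorem B}

Choose a point on a closed geodesic of $M$. Let $W$ now be the union of this closed geodesic and finitely many geodesic loops at the point which generate $\Gamma$. This is a compact geodesic graph. It is peakless, since every point of it is interior to a geodesic in it.

Let $C$ be any core containing $W$ in its interior. Its boundary is incompressible in $C-W$, because $W$ is connected and carries $\pi_1(C)$. Like the boundary of any core, it is also incompressible in $M-\inte C$. So $\partial C$ is $\pi_1$-injective in $M-W$. Its components have genus at most $1-\chi(\Gamma)$. A component that is compressible in $M$ has genus at least two, since $\Gamma$ is not cyclic.

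Apply Theorem \ref{thm:cross} to the universal cover of $M-W$, where depth is the distance from $\tW$. Using $(*)$, we obtain a constant $R$, independent of $C$, such that:
\begin{enumerate}
\item[$(**)$] if an essential simple curve $\alpha\subset\partial C$ is null-homotopic in $M$, then some loop in $\partial C$ cannot be homotoped off $\alpha$ in $\partial C$, and is freely homotopic in $M-W$ into the $R$-neighborhood of $W$.
\end{enumerate}
By Theorem A, fix a core $C_0$ containing this neighborhood in its interior.

\begin{prop}\label{prop:product}
If $C$ is a core with $C_0\subset\inte C$, then $V=C-\inte C_0$ is homeomorphic to $\partial C_0\times[0,1]$.
\end{prop}

\begin{proof}
The components of $V$ are irreducible and have incompressible boundary. Consider one, with boundary components $S_0\subset\partial C_0$ and $S\subset\partial C$.

\smallskip\noindent\emph{The product region.}
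Suppose $S$ is compressible in $M$. Take the components of the characteristic submanifold of $V$ which meet both $S_0$ and $S$. Each is either a product $I$-bundle running from $S_0$ to $S$, or a Seifert piece meeting $\partial V$ in fibered annuli. In each Seifert piece, join the annuli on $S$ to $S_0$ by disjoint thickened vertical annuli.

Doing this for all compressible $S$ gives an embedded product $F\times[0,1]\subset V$. Here $F=F\times\{1\}\subset\partial C$ and $F_0=F\times\{0\}\subset\partial C_0$ are subsurfaces with essential boundary curves. By the enclosing theorem, every essential loop in a compressible $S$ which is homotopic in $V$ into $S_0$ is homotopic in $S$ into $F$.

The same conclusion holds for an essential loop $c\subset S$ that is homotopic into $C_0$ in $M-W$. Make the homotopy transverse to $\partial C_0\cup\partial C$ and remove the inessential circles of intersection. Until it first reaches $\partial C_0$, it stays in the component $E$ of $M-\inte C_0$ containing $S$. Let $c'$ be its last circle on $S$ before then. Thus $c'$ is homotopic in $V$ into $S_0$, and is homotopic to $c$ in $E$. The inclusion $S\to E$ is a homology equivalence. By (T6), $c$ and $c'$ are homotopic in $S$.

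\smallskip\noindent\emph{The rest of the boundary is incompressible.}
Let $G$ and $G_0$ be the closures of $\partial C-F$ and $\partial C_0-F_0$. Suppose that a component of $G$ is not $\pi_1$-injective in $C$. The loop theorem gives a simple curve $\alpha\subset G$ which is essential in $\partial C$ and null-homotopic in $C$. The loop provided by $(**)$ is homotopic into $F$, and so can be homotoped off $\alpha$. This contradiction shows that $G$ is $\pi_1$-injective.

The pairs $(C,F)$ and $(C_0,F_0)$ are both homotopy equivalent to $(C,F\times[0,1])$. Let tildes denote preimages in $X$. Since $\widetilde C$ and $\widetilde C_0$ are contractible, Lefschetz duality gives
\[H_1(\widetilde G_0)\cong H^1_c(\widetilde C_0,\widetilde F_0)\cong H^1_c(\widetilde C,\widetilde F)\cong H_1(\widetilde G)=0.\]
An orientable surface with trivial first homology has simply connected components. So $G_0$ is also $\pi_1$-injective in $C$.

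\smallskip\noindent\emph{Conclusion.}
Let $V'$ be the closure of $V-(F\times[0,1])$. Then $C$ is obtained from $C_0\cup(F\times[0,1])$ by attaching $V'$ along $G_0$, extended by a collar. This expresses $\pi_1(C)$ as a graph of groups with injective edge maps, in which the vertex group $\pi_1(C_0)$ is the whole group. Therefore each component of $V'$ meets exactly one component of $G_0$, and their inclusion is a $\pi_1$-isomorphism.

By van Kampen's theorem, each component of $\partial C_0$ includes into its component of $V$ by a $\pi_1$-isomorphism. Stallings' product theorem \cite[Theorem 10.2]{He} now gives $V\cong\partial C_0\times[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem A, $M$ has an exhaustion by cores $C_0\subset C_1\subset\cdots$, each in the interior of the next. Proposition \ref{prop:product} applies with any $C_i$ in place of $C_0$. So every $C_{i+1}-\inte C_i$ is a product. Hence
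\[M\cong C_0\cup(\partial C_0\times[0,\infty))\cong\inte C_0.\qedhere\]
\end{proof}

\end{document}
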